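\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cb}{\bar{c}}

\title{Annihilating meteors visit every point infinitely often}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the meteor process, balls of a fixed radius start from a Poisson process in $\R^d$ and fly at unit speed in independent uniform directions. Two meteors that touch destroy each other. We prove the conjecture of Benjamini, Foxall, Gurel-Gurevich, Junge and Kesten (2016) that the origin is visited by infinitely many meteors, in every dimension and for every radius. For $d \ge 3$ we also show that the density at time $t$ is asymptotic to $1/(\kappa t)$, where $\kappa$ is the constant predicted by the Boltzmann equation, with no assumption that the initial state is dilute. The proofs carry to higher dimensions the potential survivors that Meisel used to study the bullet process.
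\end{abstract}

\maketitle

\section{Introduction}

In the \emph{meteor process}, closed balls of radius $\eps > 0$, called \emph{meteors}, are centered at the points of a unit intensity Poisson process on $\R^d$. Each meteor picks an independent uniform direction and follows it at unit speed. As soon as two meteors touch, both are annihilated. All the randomness is therefore in the initial state. We write $c(t)$ for the density of meteors alive at time $t$. If meteors could pass through one another, each would meet others at rate
\[
    \kappa := \beta_{d-1}(2\eps)^{d-1}\,\E|v - v'|,
\]
where $v, v'$ are independent uniform directions and $\beta_k$ is the volume of the unit ball of $\R^k$.

\begin{remark}
Some meteors overlap at time $0$. We count this as touching, so they are all annihilated at once. One could instead let overlapping pairs ignore each other. Our arguments for $d \ge 2$ apply to that convention as well, after dropping every reference to overlaps.
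\end{remark}

The meteor process was proposed by Benjamini, Foxall, Gurel-Gurevich, Junge and Kesten \cite{BFGJK}, who conjectured that for all $d$ and $\eps$ the origin is almost surely occupied by infinitely many meteors. It is an instance of \emph{ballistic annihilation} \cite{EF, BRL}. Much has been proved about ballistic annihilation on the line and about the related bullet process \cite{ST, DKJRSZ, BM, HST, Meisel}, by arguments that depend on the ordering of the particles. Recurrence is also known for annihilating random walks \cite{Arratia, CRS}, where particles receive fresh randomness at every step. Meteors in dimension $d \ge 2$ have neither feature, and we know of no earlier progress on the conjecture in any such dimension. Our main result confirms it.

\begin{theorem} \label{thm:main}
For every $d \ge 1$ and $\eps > 0$, almost surely every point of $\R^d$ is covered by infinitely many meteors.
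\end{theorem}

The conjecture is delicate because the density is expected to be only barely non-integrable. Piasecki, Trizac and Droz \cite{PTD} argued that for $d \ge 2$ the Boltzmann equation should describe ballistic annihilation at large times. For meteors this equation reads $c' = -\kappa c^2$. Matthies and Theil \cite{MT} derived the Boltzmann equation for annihilating spheres in the limit of vanishing volume fraction. We obtain the predicted decay at every fixed volume fraction when $d \ge 3$.

\begin{theorem} \label{thm:density}
For every $d \ge 3$ and $\eps > 0$,
\[
    \lim_{t \to \infty} t\,c(t) = \frac{1}{\kappa}.
\]
\end{theorem}

We do not prove this limit for $d = 2$. There we show only that $\limsup_t t\,c(t) > 0$, which is enough for Theorem~\ref{thm:main}.

\subsection{Definitions and Notation}

A meteor is a pair $z = (x, v) \in \R^d \times S^{d-1}$, with center $z(s) = x + sv$ at time $s$. We use the measure $dz = dx\,dv$, where $dv$ is the uniform probability measure, and write $|V|$ for the measure of a set $V$. The \emph{contact time} of two meteors is
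\[
    \tau(z, z') := \inf\{s \ge 0 \colon |z(s) - z'(s)| \le 2\eps\} \in [0, \infty].
\]
Computing the volume swept out at each relative velocity gives, for every $z$ and $0 \le s \le s'$,
\begin{equation} \label{eq:flux}
    |\{z' \colon s < \tau(z, z') \le s'\}| = \kappa (s' - s).
\end{equation}

Let $\omega$ be a locally finite set of meteors. A \emph{chain from $z$ by time $t$} is a sequence of distinct $z_1, \ldots, z_n \in \omega \setminus \{z\}$ with
\[
    t \ge \tau(z, z_1) > \tau(z_1, z_2) > \cdots > \tau(z_{n-1}, z_n) > 0.
\]
We call $\omega$ \emph{valid} if no two pairs share a contact time in $(0, \infty)$, and there are finitely many chains from each $z \in \omega$ by each time. Subsets of valid configurations are valid. The sets $A_t(\omega)$ of \emph{living} meteors are defined by the following rule. The set $A_0(\omega)$ consists of the meteors that overlap no other. If $\tau(z, z') = s > 0$ and both $z$ and $z'$ are alive at all times before $s$, then both are removed at time $s$, and we call them \emph{partners}. There are no other removals.

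For valid $\omega$ the rule has exactly one solution. Indeed, the outcome of a contact depends only on earlier contacts of its two participants, and tracing these dependencies back from $z$ at time $t$ only reaches meteors on chains from $z$ by time $t$. So whether $z \in A_t(\omega)$ is decided by the finite system consisting of $z$ and those meteors, once we know which of them lie in $A_0(\omega)$.

From now on $\omega$ is a Poisson process of intensity $dz$, unless we say that it is deterministic. We often use the Mecke equation \cite[Theorem 4.4]{LP}: for measurable $F \ge 0$,
\[
    \E \sum_{\substack{z_1, \ldots, z_k \in \omega \\ \text{distinct}}} F(z_1, \ldots, z_k, \omega)
    = \int \E F(z_1, \ldots, z_k, \omega \cup \{z_1, \ldots, z_k\})\,dz_1 \cdots dz_k.
\]
Together with \eqref{eq:flux}, it shows that the expected number of chains of length $n$ from a given $z$ by time $t$ is $(\kappa t)^n / n!$. Hence $\omega$ is almost surely valid, and remains so after adding any one given meteor or almost any finite tuple.

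We call $z$, which need not belong to $\omega$, a \emph{potential survivor at time $t$} if $z \in A_t(\omega \cup \{z\})$. Let $f_z(t) = f_z(t, \omega)$ be the indicator of this event. Rigid motions preserve the law of $\omega$ and act transitively on meteors, so $\E f_z(t)$ does not depend on $z$. By the Mecke equation,
\[
    \E f_z(t) = c(t).
\]
The function $c$ is non-increasing, and by \eqref{eq:flux} it is positive and continuous. Since we do not know in advance that it decays regularly, we work with the envelope
\[
    \cb(t) := \max_{1 \le s \le t} (s/t)^{5/4} c(s), \qquad t \ge 1.
\]
This is non-increasing, and
\begin{equation} \label{eq:envelope}
    c(u) \le \cb(u) \le (t/u)^{5/4}\,\cb(t) \qquad \text{for } 1 \le u \le t.
\end{equation}
In particular $\cb(t) \ge c(1) t^{-5/4}$. We say $t$ is a \emph{record time} if $\cb(t) = c(t)$.

Let $S_+$ be the set of directions with all coordinates positive, and let
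\[
    V_t := \{(y - sv, v) \colon v \in S_+,\ t/2 < s \le t,\ y \perp v,\ |y| < \eps/2\}.
\]
Then $|V_t| = \alpha t$ for a constant $\alpha > 0$. We call $s$ the \emph{arrival time} of the meteor $(y - sv, v)$. If the meteor is alive at that time, it covers the ball $B(0, \eps/2)$. The number of \emph{visitors} and the mass of \emph{potential visitors} are
\[
    X_t := \#(A_t(\omega) \cap V_t), \qquad \Lambda_t := \int_{V_t} f_z(t)\,dz.
\]

Cubes are half-open and parallel to the axes, and a meteor is in a cube if its starting point is. The letter $C$ denotes constants that may change from line to line. They depend on $d$ and $\eps$, and on an exponent $p$ or test function $\varphi$ when one has been fixed.

\subsection{Application to the Number of Visits}

Let $N_t$ count the meteors that first cover the origin during $(0, t]$. The Mecke equation gives $\E N_t = \beta_{d-1} \eps^{d-1} \int_0^t c(s)\,ds$. For $d \ge 3$, Theorem~\ref{thm:density} therefore yields
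\[
    \E N_t \sim \frac{\log t}{2^{d-1}\,\E|v - v'|},
\]
whatever the radius. In three dimensions, $c(t) \sim 3/(16 \pi \eps^2 t)$ and $\E N_t \sim \frac{3}{16} \log t$.

\subsection{Proof Overview}

Our strategy comes from Meisel's work on the bullet process \cite{Meisel}. He shows that a bullet can survive exactly when there are only finitely many faster potential survivors. His proof has three parts: a shield that protects a bullet from finitely many threats, a finite threats lemma, and a zero-one law based on the fact that an extra bullet changes the survivors by one. We use a counterpart of each. Since the renewal structure of the line is not available, we delete pairs of partners and insert potential survivors, two operations that leave all other meteors undisturbed.

The shield shows that $t\,c(t)$ cannot tend to $0$. If it did, a meteor would face so few threats that we could protect it up to time $t$ with probability much larger than $1/t$. Thus $\E \Lambda_t$ stays bounded below along a sequence of record times. Next we bound the moments of $\Lambda_t$ by an induction on scales, using that a potential survivor at time $t$ is also one at time $t/M$, when distant regions are still nearly independent. The finite threats lemma then turns potential visitors into actual ones.

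Changing finitely many meteors alters $X_t$ by an amount that is bounded in $t$. This does not directly give a zero-one law for recurrence, but it does give one for the unboundedness of $X_t$. So we prove the following strengthening of Theorem~\ref{thm:main}.

\begin{theorem} \label{thm:stronger}
Let $d \ge 2$. There are deterministic times $t_n \to \infty$ such that $\sup_n X_{t_n} = \infty$ almost surely.
\end{theorem}

For Theorem~\ref{thm:density} we justify the rate equation by a variance bound, as van den Berg and Kesten did for coalescing random walks \cite{BK}. We must show that the mass of potential survivors passing through a bounded region is concentrated. Its slow spatial fluctuations are controlled by the Poincar\'e inequality. Its rapid fluctuations are controlled by velocity averaging \cite{GLPS}, which we transfer to the sparse set of potential survivors using the matrix Chernoff bound \cite{Tropp}.

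\section{Proofs}

We start with the two operations on configurations.

\begin{lemma} \label{lem:surgery}
The following hold for deterministic valid configurations.
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
    \item \label{delete} Let $D \subseteq A_0(\omega)$ contain the partner of each of its members that is annihilated by time $t$. Then $A_s(\omega \setminus D) = A_s(\omega) \setminus D$ for all $s \le t$.
    \item \label{single} A meteor $z \notin \omega$ is a potential survivor at time $t$ if and only if it overlaps no member of $\omega$ at time $0$ and touches no living member of $\omega$ during $(0, t]$.
    \item \label{insert} Distinct meteors $z_1, \ldots, z_k \notin \omega$ all lie in $A_t(\omega \cup \{z_1, \ldots, z_k\})$ if and only if each is a potential survivor at time $t$ and $\tau(z_i, z_j) > t$ for $i \ne j$. In that case, adding them does not change the evolution of $\omega$ up to time $t$.
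\end{enumerate}
\end{lemma}

\begin{proof}
In \ref{delete}, the members of $D$ overlap nothing, so the claim holds for $s = 0$. Up to time $t$, no member of $D$ collides with a meteor outside $D$. So the sets $A_s(\omega) \setminus D$ obey the rule for $\omega \setminus D$, and we conclude by uniqueness.

Suppose new meteors $z_1, \ldots, z_k$ overlap nothing, and up to time $t$ touch neither each other nor a living member of $\omega$. Then the sets $A_s(\omega) \cup \{z_1, \ldots, z_k\}$ obey the rule for the enlarged configuration, so all $z_i$ are alive at time $t$. Conversely, suppose all $z_i$ are alive at time $t$. By \ref{delete} the other meteors evolve as they do in $\omega$, so none of these overlaps or contacts occurs. The case $k = 1$ of this equivalence is \ref{single}, and the general case then gives \ref{insert}.
\end{proof}

Influence can spread faster than the meteors move, since it jumps by $2\eps$ at each collision. The next lemma provides a local substitute for $f_z(t)$.

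\begin{lemma} \label{lem:local}
There is an integer $L \ge 1$ with the following property. For each $z = (x, v)$ and $t \ge 1$ there is an indicator $g_z(t) \ge f_z(t)$, determined by the meteors starting in $B(x, Lt)$, such that $\P(g_z(t) \ne f_z(t)) \le e^{-t}$.
\end{lemma}

\begin{proof}
Let $n = \lceil (e^2 \kappa + 1) t \rceil$. Set $g_z(t) = 1$ if there is a chain of length $n$ from $z$ by time $t$, and $g_z(t) = f_z(t)$ otherwise. Such a chain exists with probability at most $(e \kappa t / n)^n \le e^{-t}$.

To reach the starting point of the $i$th meteor of a chain from $x$, we follow $z$ forward for time at most $t$, then follow the chain backward to time $0$, making $i$ jumps of length $2\eps$. So chains of length at most $n$ start within $2t + 2\eps n$ of $x$. Whether their members overlap another meteor is determined within a further distance $2\eps$. Any $L \ge 2 + 2\eps(e^2\kappa + 3)$ will do.
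\end{proof}

\begin{lemma}[Shield lemma] \label{lem:shield}
In every dimension, $\limsup_{t \to \infty} t\,c(t) > 0$.
\end{lemma}

\begin{proof}
Assume that $t\,c(t) \to 0$. Fix $z_0 = (0, v_0)$, and call $z$ a \emph{threat} if $\tau(z_0, z) < \infty$. Let $H_j$ be the set of threats $(x, v)$ with $2^j \le |x| < 2^{j+1}$. The threats with a given direction start within $2\eps$ of a line, so $|H_j| \le C 2^j$.

For large $j$ put $u_j = 2^j/(8L)$, and let $B_j$ be the event that $g_z(u_j) = 1$ for some $z \in \omega \cap H_j$. If $B_j$ fails, every threat in $\omega \cap H_j$ is dead by time $u_j$, which is too early for it to have reached $z_0$. The event $B_j$ is determined by the meteors with
\begin{equation} \label{eq:annulus}
    \tfrac{7}{8}\,2^j \le |x| \le \tfrac{17}{8}\,2^j,
\end{equation}
and our assumption gives
\[
    \P(B_j) \le C 2^j \big(c(u_j) + e^{-u_j}\big) \to 0.
\]
Fix a large $m$ with $\P(B_j) \le 1/16$ for all $j \ge m$, and let $U = B(0, \frac32 2^m)$. Choose $N$ so that more than $N$ meteors start in $U \setminus B(0, 2\eps)$ with probability at most $1/16$, and enlarge $B_m$ to include this event.

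Let $q_j$ be the probability that none of $B_m, \ldots, B_j$ occurs, with $q_j = 1$ for $j < m$. By \eqref{eq:annulus}, $B_j$ is independent of $(B_m, \ldots, B_{j-2})$, so $q_j \ge q_{j-1} - q_{j-2}/8$. As in the Lov\'asz local lemma, induction gives $q_j \ge \frac34 q_{j-1}$. For $J > m$, let $G_J$ be the event that none of $B_m, \ldots, B_J$ occurs and no meteor starts in $B(0, 2\eps)$. The last condition is independent of the others, so
\[
    \P(G_J) \ge e^{-\beta_d (2\eps)^d} (3/4)^{J}.
\]

We now shield $z_0$ from the threats with $|x| < 2^m$. On $G_J$, let $D$ consist of those among them that lie in $A_0(\omega)$, together with the partners of any of these that are annihilated by time $u_m$. Every member of $D$ starts within $2^m + 2u_m + 2\eps$ of the origin, and hence in $U$. Consider the configuration $\omega \setminus D$. By Lemma~\ref{lem:surgery}\ref{delete}, the remaining threats with $|x| < 2^m$ are still dead at time $0$, and the remaining threats in $H_m$ are still dead by time $u_m$. The events $B_{m+1}, \ldots, B_J$ still fail, because their regions \eqref{eq:annulus} miss $U$. All other threats need more than time $2^{J-1}$ to reach $z_0$. By Lemma~\ref{lem:surgery}\ref{single}, it follows that $f_{z_0}(2^{J-1}, \omega \setminus D) = 1$.

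To bound the cost of the deletion, form $\omega'$ from $\omega$ by removing each meteor starting in $U$ independently with probability $1/2$. Given $\omega \in G_J$, we have $\omega' = \omega \setminus D$ with probability at least $2^{-N}$. The law of $\omega'$ has density at most $e^{|U|/2}$ with respect to the law of $\omega$. Therefore
\[
    c(2^{J-1}) \ge e^{-|U|/2}\,\P\big(f_{z_0}(2^{J-1}, \omega') = 1\big) \ge e^{-|U|/2}\,2^{-N}\,\P(G_J).
\]
As $U$ and $N$ do not depend on $J$, we get $2^{J-1} c(2^{J-1}) \to \infty$, a contradiction.
\end{proof}

\begin{corollary} \label{cor:records}
There are $a_0 > 0$ and record times $t_n$ with $t_{n+1} \ge 2t_n$ and $t_n c(t_n) \ge a_0$.
\end{corollary}

\begin{proof}
Given $t$, let $s \in [1, t]$ maximize $s^{5/4} c(s)$. Then $s$ is a record time, and
\begin{equation} \label{eq:record}
    s\,c(s) = (t/s)^{1/4}\,t\,\cb(t) \ge t\,\cb(t).
\end{equation}
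By Lemma~\ref{lem:shield}, there are $a_0 > 0$ and arbitrarily large $t$ with $t\,c(t) \ge a_0$. For these we have $s\,c(s) \ge a_0$ and $s^{5/4} \ge a_0 t^{1/4}$, so $s$ is arbitrarily large as well.
\end{proof}

We fix these times $t_n$ for the rest of the paper. The next lemma says that potential survivors do not cluster. Call a measure $\sigma$ on meteors \emph{$t$-spread} if it is carried by a cube of side $t$ and gives mass at most $(r/t)^{3/2}$ to every cube of side $r \in [1, t]$. Nothing is assumed about directions.

\begin{lemma} \label{lem:moments}
Fix $p \ge 1$. For every $t \ge 1$ and every $t$-spread measure $\sigma$,
\[
    \Big\| \int g_z(t)\,\sigma(dz) \Big\|_p \le C\,\cb(t).
\]
\end{lemma}

\begin{proof}
We may take $p \ge 8d$. Let $m(t)$ be the supremum over $\sigma$ of the left side divided by $\cb(t)$. Since $m(t) \le 1/\cb(t)$, the function $m$ is bounded on bounded intervals.

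Take an integer $M \ge 2$, let $t \ge M$, and put $u = t/M$. Divide the cube carrying $\sigma$ into $M^d$ cubes $Q_i$ of side $u$, and let $Y_i = \int_{Q_i} g_z(u)\,\sigma(dz)$. We have $f_z(t) \le f_z(u) \le g_z(u)$, so Lemma~\ref{lem:local} and Minkowski's inequality give
\[
    \Big\| \int g_z(t)\,\sigma(dz) \Big\|_p \le \Big\| \sum_i Y_i \Big\|_p + e^{-t/p}.
\]
The restriction of $M^{3/2} \sigma$ to $Q_i$ is $u$-spread. Hence
\[
    \|Y_i\|_p \le M^{-3/2} m(u)\,\cb(u), \qquad \sum_i \E Y_i \le c(u) + e^{-u} \le C\,\cb(u).
\]
By Lemma~\ref{lem:local}, the cubes can be split into at most $(2L+2)^d$ classes such that the $Y_i$ within each class are independent. Rosenthal's inequality \cite{Rosenthal} states that independent nonnegative variables satisfy
\[
    \Big\| \sum_i Y_i \Big\|_p \le C \sum_i \E Y_i + C \Big( \sum_i \E Y_i^p \Big)^{1/p}.
\]
Applying it to each class and using \eqref{eq:envelope}, we get
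\[
    m(t) \le C M^{5/4} \big(1 + M^{d/p - 3/2} m(t/M)\big) \le C M^{5/4} + C M^{-1/8} m(t/M),
\]
with $C$ independent of $M$. Choose $M$ so that $C M^{-1/8} \le 1/2$. Iterating shows that $m$ is bounded.
\end{proof}

Let $\Lambda_t^{(k)}$ be the measure of the set of tuples $(z_1, \ldots, z_k) \in V_t^k$ of potential survivors at time $t$ with $\tau(z_i, z_j) > t$ for all $i \ne j$. Each such tuple threatens to raise $X_t$ to at least $k$.

\begin{lemma}[Finite threats lemma] \label{lem:threats}
For each $k \ge 1$, almost surely on the event $\{\sup_n X_{t_n} < k\}$ we have $\sum_n \Lambda^{(k)}_{t_n} < \infty$.
\end{lemma}

\begin{proof}
Call this event $F$. Let $E_n$ be the event that $k \le X_{t_n} < 2k$ and $X_{t_m} < k$ for all $m < n$. The events $E_n$ are disjoint.

Take $\omega \in F$, and add to it a tuple counted by $\Lambda^{(k)}_{t_n}$. By Lemma~\ref{lem:surgery}\ref{insert}, this increases $X_{t_n}$ by exactly $k$. It does not change $X_{t_m}$ for $m < n$, as $V_{t_m}$ and $V_{t_n}$ are disjoint. So the new configuration is in $E_n$, and the added meteors are among its visitors at time $t_n$. By the Mecke equation,
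\[
    \E\big[\Lambda^{(k)}_{t_n} \one_F\big] \le \E\big[X_{t_n}^k \one_{E_n}\big] \le (2k)^k\,\P(E_n).
\]
The sum over $n$ is at most $(2k)^k$.
\end{proof}

\begin{lemma} \label{lem:positive}
If $d \ge 2$, then $\P(\sup_n X_{t_n} = \infty) > 0$.
\end{lemma}

\begin{proof}
Let $t = t_n$ be large. For each $x$, the directions $v$ with $(x, v) \in V_t$ lie in a cap of radius $C/t$, which has measure at most $C t^{1-d}$. So the part of $V_t$ in a cube of side $r \in [1, t]$ has measure at most
\[
    C t^{1-d} r^d \le C t\,(r/t)^{3/2}.
\]
A bounded number of cubes of side $t$ cover $V_t$. Since $t$ is a record time, Lemma~\ref{lem:moments} gives $\|\Lambda_t\|_2 \le C t\,c(t)$, while $\E \Lambda_t = \alpha t\,c(t)$. By the Paley--Zygmund inequality, there is $p_0 > 0$ independent of $n$ such that
\begin{equation} \label{eq:pz}
    \P\big(\Lambda_t \ge \alpha t\,c(t)/2\big) \ge 2p_0.
\end{equation}

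Next we check that most pairs of potential visitors miss each other. Suppose two members of $V_t$, with directions $v, v'$ and arrival times $s, s'$, touch at time $u$. Since $v \cdot v' \ge 0$,
\[
    \frac{|s - s'|}{\sqrt 2} \le |(u - s)v - (u - s')v'| \le 3\eps,
\]
and so $|s - s'| < 5\eps$. Divide $V_t$ into at most $Ct$ slices by cutting the range of arrival times into intervals of length $5\eps$. A member of $V_t$ can then only touch members of its own slice and the two adjacent ones.

The starting points of a slice lie in a spherical shell of bounded thickness. So the part of the slice in a cube of side $r \in [1, t]$ has measure at most
\[
    C (r/t)^{d-1} \le C t^{1/2} (r/t)^{3/2}.
\]
By Lemma~\ref{lem:moments}, the mass of potential survivors in one slice has $L^4$ norm at most $C t^{1/2} c(t)$. The largest of these masses, $\Lambda^*_t$, therefore satisfies $\|\Lambda^*_t\|_4 \le C t^{3/4} c(t)$. Combining this with \eqref{eq:pz}, for large $n$ the event
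\[
    F_n := \big\{\Lambda_t \ge \alpha t\,c(t)/2 \text{ and } \Lambda^*_t \le t^{7/8} c(t)\big\}
\]
has probability at least $p_0$. Thus infinitely many $F_n$ occur with probability at least $p_0$.

Fix $k$. Choosing $z_1, \ldots, z_k$ one at a time, we see that on $F_n$ with $n$ large,
\[
    \Lambda^{(k)}_t \ge (\Lambda_t - 3k \Lambda^*_t)^k \ge (\alpha a_0/4)^k.
\]
So when infinitely many $F_n$ occur, $\sum_n \Lambda^{(k)}_{t_n} = \infty$ for every $k$. Lemma~\ref{lem:threats} then forces $\sup_n X_{t_n} = \infty$, apart from a null event.
\end{proof}

\subsection{Zero-one law}

Annihilation passes a discrepancy from one particle to another without multiplying it. This is used for bullets in \cite{BM, Meisel} and for random walks in \cite{CRS}. Here is the version for meteors.

\begin{lemma} \label{lem:discrepancy}
If $\omega_1$ and $\omega_2$ are subsets of a deterministic valid configuration, then for all $t$,
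\[
    \#\big(A_t(\omega_1) \triangle A_t(\omega_2)\big) \le \#\big(A_0(\omega_1) \triangle A_0(\omega_2)\big).
\]
\end{lemma}

\begin{proof}
First suppose the two sets $A_0(\omega_i)$ are finite, and go through the contact times in order. The symmetric difference changes only when a pair collides in one system but not the other. In that case at least one member of the pair was already dead in the other system, and it leaves the symmetric difference. At most one meteor enters it. For infinite sets, run the two systems from the parts of $A_0(\omega_1)$ and $A_0(\omega_2)$ in a large ball. As the ball grows, the status of each meteor at time $t$ is eventually correct, so Fatou's lemma applies.
\end{proof}

\begin{corollary} \label{cor:zero_one}
$\P(\sup_n X_{t_n} = \infty) \in \{0, 1\}$.
\end{corollary}

\begin{proof}
Removing the meteors that start in $B(0, r)$ changes $A_0(\omega)$ by a finite set. By Lemma~\ref{lem:discrepancy}, it changes $X_t$ by an amount that is bounded in $t$. So for every $r$, the event is determined by the meteors starting outside $B(0, r)$, and Kolmogorov's zero-one law applies.
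\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stronger}]
Combine Lemma~\ref{lem:positive} and Corollary~\ref{cor:zero_one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d \ge 2$. By Theorem~\ref{thm:stronger}, almost surely infinitely many meteors cover $B(0, \eps/2)$. The same holds simultaneously for countably many translates of this ball whose union is $\R^d$.

The case $d = 1$ is classical (compare \cite{EF}). The members of $A_0(\omega)$ form a doubly infinite sequence of disjoint intervals with independent fair directions, and they pair off like parentheses. Because simple random walk is unbounded in both directions, every meteor has a partner, and infinitely many pairs start on opposite sides of the origin. Each such pair sweeps the whole interval between its starting points. These intervals are nested and exhaust $\R$.
\end{proof}

\subsection{Remaining proofs}

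We turn to Theorem~\ref{thm:density}. The first step is a variance bound, which will be useful on large scales.

\begin{lemma} \label{lem:variance}
For every bounded measurable $\psi$ with compact support,
\[
    \Var \int \psi(z) f_z(t)\,dz \le C\big(1 + t\,c(t)\big) \int \psi^2\,dz.
\]
\end{lemma}

\begin{proof}
Let $G = \int \psi(z) f_z(t)\,dz$. We compare $G$ with $F = \sum_{z \in A_t(\omega)} \psi(z)$. The Poincar\'e inequality for square integrable Poisson functionals \cite[Theorem 18.7]{LP} says that
\[
    \Var F \le \int \E\big(F(\omega \cup \{z'\}) - F(\omega)\big)^2\,dz'.
\]
Adding $z'$ either adds $z'$ to $A_0$ or removes from $A_0$ the disjoint balls that overlap $z'$, of which there are at most $3^d$. By Lemma~\ref{lem:discrepancy}, the set $\Delta_{z'} = A_t(\omega \cup \{z'\}) \triangle A_t(\omega)$ has at most $3^d$ elements. So by Cauchy--Schwarz,
\[
    \Var F \le 3^d \int \psi^2\,d\nu, \qquad \text{where } \nu(V) := \int \E\,\#(\Delta_{z'} \cap V)\,dz'.
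\]
Let $Q$ be the set of meteors in the unit cube. Splitting the integral over the integer translates of $Q$ and translating each back to $Q$ gives $\nu(Q) = \int_Q \E\,\#\Delta_{z'}\,dz' \le 3^d$. The measure $\nu$ is invariant under rigid motions, so it equals $\nu(Q)\,dz$. Hence $\Var F \le 9^d \int \psi^2\,dz$.

Now put $h(z, z') = \psi(z) \psi(z')\,\E[f_z(t) f_{z'}(t)]$. The Mecke equation and Lemma~\ref{lem:surgery} give
\[
    \E F^2 = c(t) \int \psi^2 + \iint_{\tau > t} h, \qquad \E FG = \iint_{\tau > t} h, \qquad \E G^2 = \iint h.
\]
Using $|h(z, z')| \le c(t) (\psi(z)^2 + \psi(z')^2)/2$ and \eqref{eq:flux}, we conclude that
\[
    \E(F - G)^2 = c(t) \int \psi^2 + \iint_{\tau \le t} h \le c(t)\,(C + \kappa t) \int \psi^2.
\]
The lemma follows from $\Var G \le 2 \Var F + 2\,\E(F - G)^2$.
\end{proof}

Let $\varphi$ be a smooth compactly supported function on $\R^d \times S^{d-1}$. For a space-time point $w = (y, s)$, define
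\[
    \varphi_w(x, v) := \varphi(x + sv - y, v), \qquad \rho^\varphi_t(w) := \int \varphi_w(z) f_z(t)\,dz.
\]
So $\rho^\varphi_t(w)$ measures the potential survivors at time $t$ whose lines pass near $w$, and its mean is $c(t) \int \varphi$. Write
\[
    b(t) := \cb(t) + 1/t, \qquad \mathcal{S}_t := \Z \cap [t/2, 2t].
\]

\begin{lemma} \label{lem:concentration}
Let $d \ge 3$ and fix $\varphi$. For large $t$,
\[
    \frac1t \sum_{s \in \mathcal{S}_t} \Var \rho^\varphi_t(0, s) \le C t^{-1/40}\,b(t)^2.
\]
\end{lemma}

\begin{proof}
Let $\ell = \lceil t^{3/4} \rceil$. Take a cube $\mathcal{D} \subseteq \Z^d$ of side $\ell \lceil t/\ell \rceil$, divided into \emph{blocks} of side $\ell$. Let $W = \mathcal{D} \times \mathcal{S}_t$, so that $\#W$ is of order $t^{d+1}$. Define
\[
    T \colon L^2(dz) \to \R^W, \qquad (Th)(w) = \int \varphi_w h\,dz.
\]
Give $\R^W$ the Euclidean norm, and let $\Pi$ be the orthogonal projection that subtracts the mean over each block at each time. The supports of the $\varphi_w$ for $w \in W$ lie in a set $U$ with $|U| \le C t^d$. Let $f$ denote the function $z \mapsto f_z(t) \one_U(z)$. The vector $\E Tf$ is constant, so
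\begin{equation} \label{eq:split}
    \sum_{w \in W} \Var \rho^\varphi_t(w) = \E\|(I - \Pi)(Tf - \E Tf)\|^2 + \E\|\Pi T f\|^2.
\end{equation}
By translation invariance, it is enough to bound each term on the right by $C t^{d + 1 - 1/40}\,b(t)^2$.

The mean of $Tf$ over a block has the form $\int \psi(z) f_z(t)\,dz$ with $\int \psi^2 \le C \ell^{-d} \le C t^{-9/4}$. Since $1 + t\,c(t) \le (t\,b(t))^2$, Lemma~\ref{lem:variance} bounds its variance by $C t^{-1/4}\,b(t)^2$. This takes care of the first term.

For the second term, we begin with the deterministic estimate
\begin{equation} \label{eq:averaging}
    \|\Pi T\|^2 \le C \ell,
\end{equation}
which is a form of the velocity averaging lemma of \cite{GLPS}. Take $h \in L^2(dz)$,and regard $Th$ as a function on all of $\R^d \times \R$. Its Fourier transform in $y$ is
\[
    \widehat{Th}(\xi, s) = \int e^{-is\,\xi \cdot v}\,\hat\varphi(-\xi, v)\,\hat h(\xi, v)\,dv.
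\]
Because $d \ge 3$, the image of $dv$ under $v \mapsto \xi \cdot v$ has density at most $C/|\xi|$. Plancherel's theorem in $s$ and Cauchy--Schwarz then give
\[
    \int |\widehat{Th}(\xi, s)|^2\,ds \le \frac{C}{|\xi|} \int |\hat h(\xi, v)|^2\,dv.
\]
For $e \in \Z^d$, let $F_e(y, s) = Th(y + e, s) - Th(y, s)$. As $|\exp(i \xi \cdot e) - 1|^2 \le 2 |\xi| |e|$, we obtain $\iint F_e^2\,dy\,ds \le C |e|\,\|h\|^2$. Differentiating $F_e$ in $y$ or $s$ only replaces $\varphi$ by another smooth compactly supported function, so every derivative of $F_e$ satisfies a bound of the same form. The Sobolev inequality on unit cubes yields $\sum_{w \in \Z^{d+1}} F_e(w)^2 \le C |e|\,\|h\|^2$. Writing the variance over a block as an average of squared differences,
\[
    \|\Pi T h\|^2 \le \ell^{-d} \sum_{|e|_\infty < \ell}\ \sum_{w \in \Z^{d+1}} F_e(w)^2 \le C \ell\,\|h\|^2.
\]
This proves \eqref{eq:averaging}.

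To improve on \eqref{eq:averaging}, we use that $f$ is supported on a sparse set with short-range dependence. Let $u = t^{9/10}$, and cover $U$ by a polynomial number of cubes $Q_i$ from a grid of side $u$. Let $P_i$ be multiplication by $g_z(u) \one_{Q_i}(z)$, and define positive semidefinite matrices
\[
    \Gamma_i := \Pi T P_i T^* \Pi, \qquad \Gamma := \sum_i \Gamma_i.
\]
The operator $P = \sum_i P_i$ is an orthogonal projection with $Pf = f$. Therefore
\begin{equation} \label{eq:restrict}
    \|\Pi T f\|^2 \le \|\Pi T P\|^2\,\|f\|^2 = \|\Gamma\|\,\|f\|^2.
\end{equation}
By \eqref{eq:envelope} we have $\E g_z(u) \le C t^{1/8}\,\cb(t)$, so \eqref{eq:averaging} gives
\begin{equation} \label{eq:mean}
    \|\E \Gamma\| \le C t^{7/8}\,\cb(t).
\end{equation}

Now we bound the individual summands. Every $z$ satisfies $\sum_{w \in W} |\varphi_w(z)| \le Ct$, so by the Schur test
\[
    \|\Gamma_i\| \le \|T P_i\|^2 \le C t \max_{w \in W} Y_{i,w}, \qquad \text{where } Y_{i,w} := \int_{Q_i} |\varphi_w(z)|\,g_z(u)\,dz.
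\]
The starting points in the support of $\varphi_w$ lie in a spherical shell of bounded thickness, and the directions from each lie in a cap of radius $C/t$. So $|\varphi_w|\,dz$ gives a cube of side $r \in [1, u]$ mass at most
\[
    C (r/t)^{d-1} \le C (u/t)^2 (r/u)^{3/2}.
\]
For every $p$, Lemma~\ref{lem:moments} and \eqref{eq:envelope} show that $\|Y_{i,w}\|_p \le C t^{-3/40}\,\cb(t)$. Taking $p$ large and using a union bound, with probability $1 - O(t^{-10})$ we have
\[
    \|\Gamma_i\| \le R := t^{19/20}\,\cb(t) \qquad \text{for all } i.
\]

The matrix Chernoff bound \cite[Theorem 1.1]{Tropp} implies that if $\Gamma'_i$ are independent positive semidefinite $N \times N$ matrices with $\|\Gamma'_i\| \le R$ and $\|\sum_i \E \Gamma'_i\| \le R$, then
\[
    \P\Big( \Big\| \sum_i \Gamma'_i \Big\| \ge \lambda R \Big) \le N (e/\lambda)^\lambda \qquad \text{for } \lambda \ge 1.
\]
Let $\Gamma'_i = \Gamma_i \one\{\|\Gamma_i\| \le R\}$. By Lemma~\ref{lem:local}, the cubes split into a bounded number of classes within which these matrices are independent. The condition on the means holds for large $t$ by \eqref{eq:mean}. Applying the bound to each class with $\lambda = t^{1/40}$, we find that $\|\Gamma\| \le C t^{39/40}\,\cb(t)$ with probability $1 - O(t^{-10})$. On the exceptional event we still have $\|\Gamma\| \le C\ell$ and $\|f\|^2 \le C t^d$. As $\E\|f\|^2 \le C t^d c(t)$, inequality \eqref{eq:restrict} gives
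\[
    \E\|\Pi T f\|^2 \le C t^{d + 39/40}\,\cb(t)\,c(t) + C t^{d - 9} \le C t^{d + 1 - 1/40}\,b(t)^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
For a meteor $z$, whose choice does not matter, define
\[
    I_t(s) := \int \E[f_z(t) f_{z'}(t)]\,\one\{s < \tau(z, z') \le s + 1\}\,dz'.
\]
We first show that
\begin{equation} \label{eq:chaos}
    \sum_{s \in \mathcal{S}_t} \big|I_t(s) - \kappa\,c(t)^2\big| = o\big(t\,b(t)^2\big).
\end{equation}
Let $\mu_s$ be the image of the measure $f_z(t)\,dz$ under $(x, v) \mapsto (x + sv, v)$, so that $\int \varphi\,d\mu_s = \rho^\varphi_t(0, s)$. The distance between two meteors is a convex function of time, and hence
\[
    I_t(s) = \E \iint K\,d\mu_s\,d\mu_s, \qquad K(z, z') := \one\{x \in [0,1)^d,\ 0 < \tau(z, z') \le 1\}.
\]
The function $K$ has compact support, is continuous almost everywhere, and has integral $\kappa$ by \eqref{eq:flux}. Given $\eta > 0$, we can therefore find $K^- \le K \le K^+$ with $\iint (K^+ - K^-) \le \eta$, where $K^\pm$ are finite sums of products $\varphi(z) \psi(z')$ of smooth compactly supported functions. Each product satisfies
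\[
    \Big| \E\big[\rho^\varphi_t(0, s) \rho^\psi_t(0, s)\big] - c(t)^2 \int \varphi \int \psi \Big| \le \Var \rho^\varphi_t(0, s) + \Var \rho^\psi_t(0, s).
\]
We obtain \eqref{eq:chaos} by applying Lemma~\ref{lem:concentration} and then letting $\eta \to 0$.

Now let $t \le t' \le 2t$. Summing over the possible partners of $z$, the Mecke equation and Lemma~\ref{lem:surgery}\ref{insert} give
\[
    c(t) - c(t') = \int_{t < \tau(z, z') \le t'} \P\big(f_z(s) = f_{z'}(s) = 1 \text{ for all } s < \tau(z, z')\big)\,dz'.
\]
The integrand lies between $\E[f_z(t') f_{z'}(t')]$ and $\E[f_z(t) f_{z'}(t)]$. So \eqref{eq:chaos}, applied at times $t'$ and $t$, shows that uniformly in $t'$,
\begin{equation} \label{eq:rate}
    \kappa (t' - t)\,c(t')^2 - o\big(t\,b(t)^2\big) \le c(t) - c(t') \le \kappa (t' - t)\,c(t)^2 + o\big(t\,b(t)^2\big).
\end{equation}

Write $a(t) = t\,c(t)$. If $t$ is a large record time, then $c(t/2) \le 3c(t)$ and $b(t/2) \le 3b(t)$. The first inequality of \eqref{eq:rate} on the interval $[t/2, t]$ becomes
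\[
    \tfrac{\kappa}{2}\,a(t)^2 \le 3a(t) + o\big((a(t) + 1)^2\big).
\]
Thus $a$ is bounded along record times. By \eqref{eq:record}, it follows that $b(t) = O(1/t)$, so the errors in \eqref{eq:rate} are $o(1/t)$.

Finally, fix a small $\delta > 0$ and take $t' = (1 + \delta) t$. For large $t$, \eqref{eq:rate} gives $c(t) - c(t') \le C\delta/t$, so its two outer expressions differ by at most $C\delta^2/t$. Hence
\[
    \big|a(t') - a(t) - \delta\,a(t)\big(1 - \kappa\,a(t)\big)\big| \le C \delta^2,
\]
with $C$ independent of $\delta$. We may assume $a_0 < 1/(2\kappa)$ in Corollary~\ref{cor:records}. There is then a constant $C'$, independent of $\delta$, such that the step from $t$ to $t'$
\begin{enumerate}[label=(\alph*)]
    \item raises $a$ by at least $\delta^2$ if $a_0 \le a(t) \le 1/\kappa - C'\delta$,
    \item lowers $a$ by at least $\delta^2$ if $a(t) \ge 1/\kappa + C'\delta$, and
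    \item always changes $a$ by at most $C'\delta$.
\end{enumerate}
Start from a large $t_n$, where $a(t_n) \ge a_0$. The values $a((1 + \delta)^j t_n)$ eventually come within $2C'\delta$ of $1/\kappa$ and stay there. Since $c$ is monotone, $|a(t) - 1/\kappa| \le C\delta$ for all large $t$. Letting $\delta \to 0$ completes the proof.
\end{proof}

\end{document}
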